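\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,geometry,enumitem}
\usepackage[hidelinks]{hyperref}

\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\dist}{dist}
\newcommand{\Cc}{\mathcal{C}}
\newcommand{\Ac}{\mathcal{A}}
\newcommand{\Tc}{\mathcal{T}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\pp}{\mathfrak{p}}
\newcommand{\cl}[1]{\overline{#1}}

\newtheorem*{theorem*}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\begin{document}
\begin{abstract}
We prove that a valuation ring of transcendence degree at most four over a field of characteristic $p>0$ is a filtered colimit of smooth algebras over any perfect subfield of that field. This is the weak form of Zariski's local uniformisation for fourfolds. There is no restriction on $p$ or on the valuation, and the function field is not extended. We give applications to invariants of local rings, and to rational places over imperfect fields.
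\end{abstract}
\title{Uniformisation by smooth schemes in codimension four}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section*{Introduction}
Many uses of resolution of singularities require it only in small codimension. Haution \cite{Hau} deduced from Lipman's theorem on surfaces \cite{Lip} a desingularisation up to codimension two, and showed that regular schemes detect operations of degree at most two on algebraic cycles. In dimension three, resolution is a theorem of Cossart and Piltant \cite{CP}.

In dimension four and small characteristic, the problem has remained open even along a single valuation. In arbitrary dimension, local uniformisation is known for Abhyankar valuations \cite{KK}, and after a purely inseparable extension of the function field \cite{Tem}. Resolution in characteristic large with respect to the dimension is reported in \cite{PS}. Our result concerns every characteristic.

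\begin{theorem*}
Let $k$ be a perfect field of characteristic $p>0$, and $V$ a valuation ring containing a field $k'\supset k$. If the fraction field of $V$ has transcendence degree $\leq 4$ over $k'$, then $V$ is a filtered colimit of smooth $k$-algebras.
\end{theorem*}

Thus if $V$ is a valuation ring of the function field of a $k$-variety $X$, with centre of codimension $\leq 4$, then $\Spec V\to X$ factors through a smooth variety $Y$. We do not prove that $Y\to X$ can be taken birational: the variety $Y$ may have larger dimension than $X$. Nor do we obtain a global resolution, or the same statement in dimension five.\\

We fix the notation in \S\ref{sect:conv}. As in \cite{Ked,Tem}, we argue by induction on the transcendence defect, which is at most three here. The point of \S\ref{sect:generic} is that adding generic variables costs nothing in this induction. Together with a theorem of Temkin on curves, this reduces the problem to an equation $z^p=f(u)$, where $f$ is a polynomial over a field of smaller defect. It is then enough to make $f$ linear.

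In \S\ref{sect:taylor} we give a procedure which lowers the degree of a polynomial. It moves the field of coefficients by a generic Taylor expansion.

In \S\ref{sect:additive} we show that this procedure applies to equations which are additive in $u$. This is the heart of the proof. We bound orders of vanishing modulo $p$-th powers, in the spirit of \cite{Gir,Moh}. The bounds come from choosing the centres of our discs among rational functions of low degree, by Dirichlet's principle.

In \S\ref{sect:insep} we pass to an arbitrary polynomial $f$, and prove the theorem. Applications are given in \S\ref{sect:detect}. The results of \cite{Lip,CP} are not used.

\section{Terminology and conventions}\label{sect:conv}
\subsection{Algebras} We work over a perfect field $k$ of characteristic $p>0$. A morphism from a finitely generated algebra is \emph{smoothable} if it factors through a smooth algebra. An algebra is \emph{ind-smooth} if every such morphism to it is smoothable, that is, if it is a filtered colimit of smooth algebras. Fields and discrete valuation rings are ind-smooth \cite{Pop}. We write $l_p$ for the largest power of $p$ dividing an integer $l$, and $\partial^{(j)}$ for Hasse derivatives.

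\subsection{Analytic fields} An \emph{analytic field} is an extension $K$ of $k$, complete for an absolute value which is trivial on $k$ and has dense value group. Its valuation ring is $K^\circ$. A bar denotes topological closure. For $f\in K$ we let
\[
\|f\|=\inf_{h\in K}|f-h^p|.
\]
Let $\rk K$ be the sum of the rational rank of the value group and the transcendence degree of the residue field. We write $K\in\Cc_m$ if $K$ has a dense finitely generated subfield of transcendence degree $\leq \rk K+m$. Then $[K:K^p]$ is finite. The class $\Cc_m$ is stable under finite extensions and under $K\mapsto K^p$.

A field in $\Cc_0$ is the completion of a group algebra $\kappa[\Lambda]$ for a monomial absolute value, where $\kappa$ is the residue field and $\Lambda$ is the value group, which is finitely generated \cite[Theorem~3.4]{KK}.

\subsection{Generators} Let $N=\cl{M(x)}$. The \emph{radius} $r$ of $x$ over $M$ is the infimum of $|x-\alpha|$, for $\alpha$ algebraic over $M$. If it is attained, then $x$ is algebraic or $\rk N>\rk M$; so $M\in\Cc_m$ implies $N\in\Cc_m$. Otherwise we call $x$ \emph{terminal}. The roots of a nonzero polynomial $h$ are then at distance $>r$ from $x$, whence
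\begin{equation}\label{eq:cauchy}
|\partial^{(j)}h(x)|\,r^j<|h(x)|\qquad (j\geq1).
\end{equation}
Thus $|h|$ is constant on a disc of radius slightly larger than $r$ around $x$. It follows that $M[x]$ is dense in $N$, and that \eqref{eq:cauchy} extends to $N$. No number larger than $r$ satisfies \eqref{eq:cauchy}, even with weak inequalities.

We call $x$ \emph{centred} if it is terminal and $r=\dist(x,M)$. Finitely many polynomials then keep their absolute values when $x$ is replaced by a suitable element of $M$. So $N/M$ is immediate, and $\|\cdot\|$ has the same meaning in $M$ and $N$.

\subsection{Admissible extensions}\label{conv:adm} Let $\alpha$ be algebraic over $K$, and $\rho>0$ with $\rho\geq\dist(\alpha,K)$. The supremum norm on the disc of centre $\alpha$ and radius $\rho$ is an absolute value on $K(\eta)$. Let $K'$ be the completion. When $\alpha=0$ we call $\eta$ a \emph{Gauss variable}. A finite tower of such extensions is \emph{admissible}.

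We have $\rk K'=\rk K+1$, so $\Cc_m$ is stable under admissible extensions. For $h\in K(\eta)$, the number $|h|$ is the limit of $|h(t)|$ as $t\in K$ and $|t-\alpha|$ decreases strictly to $\rho$. So $\|\cdot\|$ has the same meaning in $K$ and $K'$. The same disc defines an admissible extension of any analytic field $L\supset K$, and we make this base change without comment. If $L=\cl{K(x)}$, it preserves the radius of $x$, and a centred element of positive radius remains centred.

\subsection{Ultrapowers} Limits of sequences are taken along a fixed non-principal ultrafilter. The bounded sequences of $K$ modulo null sequences form an analytic field $K^*$. It is spherically complete, with value group $\mathbb R_{>0}$. So a finite-dimensional normed space over $K^*$ has an orthonormal basis.

\section{Adding generic variables}\label{sect:generic}
Let $V$ be a valuation ring with maximal ideal $\mm$, and $\pp$ a prime ideal of $V$. Let $R=k[X_1,\dots,X_n]/I$ be a domain, and $R\to V$ a morphism, given by $P\in V^n$. Assume that $R$ is smooth at the preimage of $\pp$; this holds if $R\subset V$ and $\pp=0$. We may then choose $F=(F_1,\dots,F_c)$ in $I$, a Jacobian minor $\delta$ of order $c$, and a polynomial $h$ with $hI\subset(F)$, such that $g=\delta h$ satisfies $g(P)\notin\pp$. The next statement is a variant of Tougeron's lemma \cite[\S5]{Art}.

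\begin{lemma}\label{lemm:toug}
Let $S$ be an ind-smooth algebra, and $x\in S^n$ with $F(x)\in g(x)^2S^c$. If some morphism $S\to V/g(P)^2\mm$ sends $x$ to $P$, then $R\to V$ is smoothable.
\end{lemma}
\begin{proof}
We may assume that $S=k[T]/(H)$ is standard smooth. Lift $x$ to $k[T]$, and $T$ to $V$. The algebra $S_1=k[T,Z]/(H-g(x)^2Z)$ maps to $V$, sending $Z$ into $\mm$. It is smooth at the preimage of $\mm$, and $F(x)=g(x)^2e$ for some $e\in S_1^c$.

Complete the Jacobian matrix of $F$ at $x$ by coordinate rows to a square matrix $J$ of determinant $\delta$. Put $X=x+g\cdot\operatorname{adj}(J)Y$. Then
\[
F_i(X)=g\delta\cdot\big(Y_i+he_i+hQ_i(Y)\big),
\]
where $g,\delta,h$ are evaluated at $x$, and $Q_i$ has order $\geq 2$. Let $S_2$ be the quotient of $S_1[Y]$ by the $c$ expressions in parentheses. Send $Y$ to $J(P-x)/(g\delta)$, whose entries lie in $\mm$. This defines $S_2\to V$ with $X\mapsto P$, and a localisation of $S_2$ is a smooth domain mapping to $V$. In this domain $h(X)\neq0$, hence $I(X)=0$.
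\end{proof}

\begin{corollary}\label{cor:comp}
Let $R\subset V$ be a finitely generated subalgebra.
\begin{enumerate}[label=(\roman*)]
\item If $R\to V_\pp$ is smoothable and $V/\pp$ is ind-smooth, then $R\to V$ is smoothable.
\item Let $V$ have rank one. If $R\to\widehat V$ is smoothable, so is $R\to V$. If $V$ is ind-smooth, so is $\widehat V$.
\item If $V=K^\circ$ and $R\to K'^\circ$ is smoothable for an admissible extension $K'/K$, then $R\to V$ is smoothable.
\end{enumerate}
\end{corollary}
\begin{proof}
(i) This is the analogue of the reduction to rank one in \cite{NS}. Let $R\to S\to V_\pp$ be a factorisation through a smooth domain with generators $T_i$. Choose $b\in V-\pp$ with $bT_i\in V$. Treating $b$ as a variable, let $R'\subset S[b^{\pm1}]$ be generated by $R$, $b$ and the $bT_i$. Then $R'$ maps to $V$ and is smooth at the preimage of $\pp$. We may assume that $\pp\neq\mm$, so that $\pp\subset g(P)^2\mm$. Lemma~\ref{lemm:toug} applies to $R'$ and the ind-smooth algebra $V/\pp$.

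(ii) This follows from Lemma~\ref{lemm:toug}, since $V$ is dense in $\widehat V$.

(iii) We may assume that $K'$ is the completion of $K(\eta)$, as in \ref{conv:adm}. By (ii), the morphism from $R$ to the valuation ring $V'$ of $K(\eta)$ is smoothable. Consider the functions $h$ such that $|h(t)|\leq1$ whenever $|t-\alpha|$ is slightly larger than $\rho$. They form a valuation ring $V^+\subset V'$, whose image in the residue field of $V'$ is a field or a discrete valuation ring. By (i), the morphism $R\to V^+$ is smoothable. Now substitute a suitable $t\in K$ for $\eta$.
\end{proof}

By (ii) and the uniformisation of Abhyankar valuations \cite{KK}, the ring $K^\circ$ is ind-smooth when $K\in\Cc_0$.

\begin{definition}
Let $m\geq1$. A field in $\Cc_m$ is \emph{$m$-simple} if it has an admissible extension of the form $\cl{N(u)}$, with $N\in\Cc_{m-1}$.
\end{definition}

\begin{proposition}\label{prop:simple}
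Assume that $N^\circ$ is ind-smooth for every $N\in\Cc_{m-1}$. If $K$ is $m$-simple, then $K^\circ$ is ind-smooth.
\end{proposition}
\begin{proof}
By Corollary~\ref{cor:comp}~(iii) we may assume that $K=\cl{N(u)}$, with $u$ terminal of radius $r$. Let $R\subset K^\circ$ and $P,F,g$ be as above. Choose polynomials $x\in N[U]^n$ with $x(u)\equiv P$ modulo $g(P)^2\mm$. Choose $e\in N$ with $|e|>r$, such that the $x_i$, the $F_i(x)$ and $g(x)$ have constant absolute value on the disc of radius $|e|$ around $u$.

Let $\eta$ be a Gauss variable of radius $|e|$ over $K$, and $N'=\cl{N(u+\eta)}$. The radius of $u+\eta$ over $N$ is attained, so $N'\in\Cc_{m-1}$. Let $S$ be the localisation of $N'^\circ[Z]$ at the centre of the point $Z=-\eta/e$. Substitute $U=u+\eta+eZ$. Then $x\in S^n$, the element $g(x)$ is a constant times a unit, and its square divides $F(x)$. By Lemma~\ref{lemm:toug} the morphism $R\to\cl{K(\eta)}^\circ$ is smoothable, and Corollary~\ref{cor:comp}~(iii) concludes.
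\end{proof}

We will use the following result of Temkin \cite[\S3.2]{Tem}. \emph{On a smooth analytic curve over a perfect analytic field, a point of type $1$ or $4$ has a neighbourhood isomorphic to a closed disc over a finite extension of that field.}

\begin{proposition}\label{prop:temkin}
Let $L\in\Cc_m$, with $m\geq1$. After an admissible extension, $L$ is finite and purely inseparable over a field $\cl{N(u)}$ with $N\in\Cc_{m-1}$.
\end{proposition}
\begin{proof}
Add two Gauss variables of multiplicatively independent radii. We may assume that $L\notin\Cc_{m-1}$. Then $L$ is a completion of the function field of a curve over a subfield $B\in\Cc_{m-1}$, which contains these variables and has $\rk B=\rk L$.

Apply Temkin's result over the completed perfection of $B$. We obtain a finite separable extension $B'/B$ and a coordinate $T$ on a disc, such that $T$ generates $LB^{1/p^\infty}$ topologically over $B'B^{1/p^\infty}$. By approximation, we may take for $T$ a separating rational function defined over $B^{1/p^\infty}$. For a large power $Q$ of $p$, the field $LB^{1/Q}$ is then separable over $\cl{B'B^{1/Q}(T)}$, and equal to it by Krasner's lemma. Taking $Q$-th powers shows that $L^QB\subset L$ has the required form.
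\end{proof}

\section{Taylor expansions}\label{sect:taylor}
The first two lemmas are elementary forms of the almost smoothness of valuation rings studied in \cite[Chapter~6]{GR}. Let $E$ be an analytic field with $[E:E^p]$ finite, and $0<\gamma<1$. A $p$-basis $t=(t_i)$ is \emph{$\gamma$-orthogonal} if $|\sum h_\beta^pt^\beta|\geq\gamma\max|h_\beta^pt^\beta|$, where $0\leq\beta_i<p$. For a power $Q$ of $p$, the monomials with $\beta_i<Q$ are then $\gamma^Q$-orthogonal over $E^Q$. Taking $Q\leq p|\beta|$ larger than all $\beta_i$, we obtain
\begin{equation}\label{eq:taylor}
|\partial^{(\beta)}h|\cdot\prod_i(\gamma^p|t_i|)^{\beta_i}\leq|h|\qquad(h\in E).
\end{equation}

\begin{lemma}\label{lemm:basis}
\begin{enumerate}[label=(\roman*)]
\item Any element $t_1$ with $\|t_1\|/|t_1|$ close enough to $1$ is part of a $\gamma$-orthogonal $p$-basis.
\item If $|f-f'|<\|f\|$, the analytic fields $E(f^{1/p})$ and $E(f'^{1/p})$ are isomorphic.
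\end{enumerate}
\end{lemma}
\begin{proof}
(i) Given $F=E^p(t_1,\dots,t_{i-1})$, choose $t_i\notin F$ with $|t_i|$ close to $\dist(t_i,F)$. If $\alpha$ has degree $<p$ over $F$, averaging its conjugates gives $|t_i-\alpha|\geq\dist(t_i,F)$. By factoring polynomials, we see that $1,t_i,\dots,t_i^{p-1}$ are as nearly orthogonal over $F$ as we wish.

(ii) Subtracting a $p$-th power from $f$ and $f'$, we may assume that $t_1=f$ and $|f'-f|<\gamma^p|f|$. By \eqref{eq:taylor}, the Taylor substitution $t_1\mapsto f'$ is an endomorphism at distance $<1$ from the identity. It is therefore an automorphism.
\end{proof}

\begin{lemma}\label{lemm:lift}
Let $A$ be a Banach $k$-algebra, $\theta<1$, and $j\colon E\to A$ a $k$-linear isometry with $j(1)=1$ and $|j(hh')-j(h)j(h')|\leq\theta|hh'|$. Let $t$ be a $\gamma$-orthogonal $p$-basis, with $\theta'=\theta/\gamma^2<1$. There is a ring morphism $\iota\colon E\to A$ such that $\iota(t_i)=j(t_i)$ and $|\iota(h)-j(h)|\leq\theta'|h|$.
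\end{lemma}
\begin{proof}
Let $\iota_Q(\sum h_\beta^Qt^\beta)=\sum j(h_\beta)^Qj(t)^\beta$. Then $\iota_{pQ}-\iota_Q$ has norm $\leq\theta'^Q$, and $\iota_Q$ is multiplicative up to the same error. Take the limit.
\end{proof}

\subsection*{Equations} An \emph{equation} over an analytic field $N$ is a pair $(\ell,c)$, where $\ell\in N^\circ[Y]$ is additive, $c\in N$, and
\[
\inf_{y,z\in N}|c+\ell(y)+z^p|\leq1.
\]
We require that $\ell$ have degree $q\geq p$ and leading coefficient $a$ with $\|a\|=|a|=1$. We also allow $\ell=0$; then we set $q=p$, and ignore $a$ and $y$ everywhere. Note that $|ay^q+z^p|=\max(|y|^q,|z|^p)$.

Two equations are \emph{equivalent} if one passes from the first to the second by the following moves.
\begin{itemize}
\item Make an admissible extension.
\item Replace $c$ by $c'$, where $|c+\ell(\upsilon)+z^p-c'|<1$ for some $\upsilon,z\in N$.
\item If $|c|\leq t$ with $t>1$, change the coefficients of $\ell$ by less than $1/t$.
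\end{itemize}
Let $u$ be an element of an extension of $N$ in which $\|a\|=1$. It is a \emph{solution} if $\|c+\ell(u)\|\leq1$. Then $|u|^q\leq\max(1,|c|)$. So the moves preserve solutions, after replacing $u$ by $u-\upsilon$.

A \emph{presentation of degree $D$ over $M$} is an equality $N=\cl{M(x)}$, where $\ell\in M[Y]$ and $c\in M[x]$ has degree $D$.

The next lemma plays the role of Hironaka's preparation of a polyhedron \cite{Hir}. We consider power series over $N$, with two weighted supremum norms $|\cdot|_\rho\leq|\cdot|_1$. The coefficients of $\ell$ may be series of $1$-norm $\leq1$, provided that the leading one differs from $a$ by a series of $\rho$-norm $<1$.

\begin{lemma}\label{lemm:prep}
Let $\psi\geq1$ and $t>1$. Assume that $|e|_1\leq\psi$ and $|e+\ell(y)+z^p|_\rho\leq t$, with $y,z$ of finite $\rho$-norm. Then $y=y'+y''$ and $z=z'+z''$, where
\[
|y'|_1^q,\ |z'|_1^p\leq\psi\qquad\text{and}\qquad|y''|_\rho^q,\ |z''|_\rho^p\leq t.
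\]
In particular $e'=e+\ell(y')+z'^p$ satisfies $|e'|_1\leq\psi$ and $|e'|_\rho\leq t$.
\end{lemma}
\begin{proof}
Put in $y',z'$ all the monomials satisfying the first bounds, so that $|e'|_1\leq\psi$. Suppose that $t''=\max(|y''|_\rho^q,|z''|_\rho^p)$ exceeds $t$. Then $e'+ay''^q+z''^p$ has $\rho$-norm $<t''$. So some monomial of $ay''^q+z''^p$ has the same size as the corresponding monomial of $e'$. But its $1$-norm exceeds $\psi$.
\end{proof}

\subsection*{Charts} A \emph{chart} on $N$ consists of an analytic subfield $E$ with a $\gamma$-orthogonal $p$-basis, elements $v_1,\dots,v_n$ with $E[v]$ dense in $N$, and positive numbers $\varrho_i\geq|v_i|$. Let $\Ac$ be the algebra of series over $E$ converging on the polydisc of radii $\varrho_i$. We write $h(P)\in N$ for the value of $h\in\Ac$ at $v$. When an equation is given, we require that $a$ belong to the $p$-basis, and that the coefficients of $\ell$ come from elements of $\Ac$ of norm $\leq 1$.

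The \emph{directions} of the chart are the variables, and the elements $t_i\neq a$ of the $p$-basis. Taylor's formula gives a ring morphism
\[
\varphi\colon\Ac\to N[[\tau]],\qquad h\mapsto\sum_\beta(\partial^{(\beta)}h)(P)\,\tau^\beta,
\]
with one $\tau_i$ for each direction. We give $\tau_i$ the weight $\varrho_i$, resp.\ $\gamma^p|t_i|$. This defines a norm $|\cdot|_1$, and $|\varphi h|_1\leq|h|$ by \eqref{eq:taylor}. Multiplying the weights by numbers $\rho_i\leq1$ defines $|\cdot|_\rho$.

The \emph{radius} $r_i$ of a direction is the largest $\rho\in[0,1]$ such that the expansion of every $h$ in that direction has $\rho$-norm $|h(P)|$. Composing the derivatives, we see that $|\varphi h|_\rho=|h(P)|$ whenever $\rho_i\leq r_i$ for all $i$.

\begin{proposition}\label{prop:change}
Consider an equation, and a chart with $n$ variables over $E\in\Cc_j$. Assume that $c=e(P)$, where $|e|\leq T^D$ and $T\geq1$. If some direction has radius $r<1/T$, then an equivalent equation has a presentation of degree $<D$ over a field in $\Cc_{j+n-1}$.
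\end{proposition}
\begin{proof}
We expand in this direction only. Let $r<\rho<1/T$, and let $\eta$ be a Gauss variable over $N$ of radius $|\tau|_\rho$. Put $h(P')=(\varphi h)(\eta)$, and let $M'$ be the closed subfield of $N'=\cl{N(\eta)}$ generated by these values. Let $\varphi'h\in M'[[\tau]]$ be the expansion at $P'$. It is a translate of $\varphi h$, with the same $1$-norm and $\rho$-norm. As $h(P)=(\varphi'h)(-\eta)$, we have $N'=\cl{M'(\eta)}$.

The element $\eta$ is not a Gauss variable over $M'$: otherwise $|h(P)|=|\varphi h|_\rho$ for all $h$, and $\rho\leq r$. On the other hand $|h(P')-h|<|h|$ for $h\in E^\times$. So the graded residue field of $M'$ contains that of $E$, and the class of $\eta$ is algebraic over it. Hence $\rk M'>\rk E$. As $M'$ is generated by $n$ elements over a copy of $E$, it lies in $\Cc_{j+n-1}$.

Fix $t>1$ with $trT<1$, and $y,z\in\Ac$ such that $e+\ell(y)+z^p$ has absolute value $<t$ at $P$. Take $\rho$ so close to $r$ that $t\rho T<1$, and that the expansion of this element has $\rho$-norm $<t$. Lemma~\ref{lemm:prep} over $M'$ gives series $y',z',e'$ with $|e'|_1\leq T^D$ and $|e'|_\rho\leq t$. We may replace $c$ by $e'(-\eta)$. The terms of degree $\geq D$ have absolute value $\leq(T\rho)^D<1$, and may be dropped. Finally, replacing the coefficients of $\ell$ by their values at $P'$ changes them by at most $\rho<1/t$.
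\end{proof}

\begin{corollary}\label{cor:top}
Consider a presentation of degree $D\geq 1$ over $M\in\Cc_j$, with $x$ terminal of radius $r$. Assume that the leading coefficient satisfies $|c_D|r^D<1$, or that $p\mid D$ and $\|c_D\|r^D<1$ in $M$. Then an equivalent equation has a presentation of smaller degree over a field in $\Cc_j$.
\end{corollary}
\begin{proof}
Subtracting a $p$-th power, we may assume that $|c_D|r^D<1$. Take $E=M$, $v=x$, and $\varrho$ large. Then $|c|=|c_D|\varrho^D$, and the direction $x$ has radius $r/\varrho$.
\end{proof}

\section{Lowering the degree of an additive equation}\label{sect:additive}
\begin{proposition}\label{prop:additive}
Consider an equation with a presentation $N=\cl{M(x)}$ of degree $D\geq q$, where $M\in\Cc_j$ and $x$ is terminal. Assume one of the following.
\begin{enumerate}[label=(\Roman*)]
\item The element $x$ is not centred.
\item The element $x$ is centred, and $j=0$.
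\item We have $j=1$ and $M=\cl{B(y)}$ with $B\in\Cc_0$, and the value group of $M$ is not finitely generated.
\end{enumerate}
Then an equivalent equation has a presentation of degree $<D$ over a field in $\Cc_j$.
\end{proposition}

The proof takes up this section.

\subsection{Orders of vanishing}
Let $\kappa\subset\kappa'$ be fields, and $\bar x\in\kappa'-\kappa$. Fix a finite $p$-basis of $\kappa$, consisting of elements $t_i$ and possibly one further element $a\notin\kappa'^p$. For $G\in\kappa[X]$, let $\widehat G\in\kappa'[[\tau]]$ be its Taylor expansion at $\bar x$ with respect to $X$ and the $t_i$. In both rings, consider the subgroups
\[
\Tc_0=0,\qquad\Tc_1=\{z^p\},\qquad\Tc_2=\{z^p+ay^q\},
\]
and put $q_0=1$, $q_1=p$, $q_2=q$. Membership of $\Tc_i$ can be tested one monomial at a time.

\begin{lemma}\label{lemm:order}
Let $G\notin\Tc_i$ have degree $l$. Let $o$ be the least degree of a monomial of $\widehat G$ outside $\Tc_i$.
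\begin{enumerate}[label=(\roman*)]
\item If $i=0$, or if $i=1$ and all first derivatives of $G$ vanish, then $o\leq l/2$.
\item If a first derivative $\partial G$ is nonzero, then $o\leq1+\deg(\partial G)/2$.
\item Let $J$ be a multiple of $q_i$. If $l/2<J$, then $o\leq J$. If $l<J$, then $o\leq J/2$.
\item If $D\geq\max(l,q_i)$, then $o<D$.
\end{enumerate}
\end{lemma}
\begin{proof}
Suppose that $\bar x$ has a minimal polynomial $\Psi$, necessarily of degree $\geq2$. If all first derivatives of $\Psi$ vanished at $\bar x$, they would be zero. Then $\Psi=\sum a^\beta\Psi_\beta^p$ with $\Psi_\beta(\bar x)=0$, which is absurd. So $\widehat\Psi$ has order one. This proves the case $i=0$ (which is clear for $\bar x$ transcendental), and (ii) follows.

If all first derivatives vanish, write $G=\sum_{\beta<p}a^\beta G_\beta^p$. Then $\widehat G=\sum a^\beta\widehat G_\beta^p$. If $G_\beta\neq0$ for some $\beta\geq i$, we get $o\leq l/2$; this proves (i). In all remaining cases $G$ is $H$, or is $aH^Q$ modulo $p$-th powers, where $H$ has a nonzero first derivative and $Q<q_i$ is a power of $p$ (with $Q=1$ in the first case). Then
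\[
o\leq Q\big(1+\lfloor\deg(\partial H)/2\rfloor\big).
\]
This gives the first part of (iii). If $l<J$, some nonzero $\partial H$ has degree $\leq J/Q-2$: use $\partial_XH$, unless $H\in\kappa[X^p]$. This gives the second part.

The same formula gives (iv), unless $p=2$, $D=2Q$, and $H=bX^2+b'$ has all first derivatives vanishing at $\bar x$. In that case $v=\bar x^2$ satisfies $\partial b'=v\,\partial b$ for every $\partial$, and some $\partial b$ is nonzero. So $v\in\kappa$. From $\partial^2=0$ we get $\partial v=0$ for this $\partial$, and from $\partial\partial'=\partial'\partial$ we get $\partial'v=0$ for the others. Hence $v\in\kappa^2[a]\cap\kappa'^2=\kappa^2$, contradicting $\bar x\notin\kappa$.
\end{proof}

\subsection{Limit charts}\label{sub:limit}
We will use sequences of charts with a fixed field $E$, where $\gamma$ tends to $1$ and the $\varrho_i$ have positive finite limits. There will be a variable $X$, and possibly a second variable $W$. Let $\kappa\subset\kappa'$ be the residue fields of $E^*\subset N^*$. From now on $r_i$ is the limit of the radii of a direction. We put $r=\min r_i$ and $\mathbf r^\beta=\prod r_i^{\beta_i}$.

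Only finitely many Taylor coefficients will matter, and for these all $Q$-th powers are constants when $Q$ is a large power of $p$. Rescaling by $Q$-th powers of $E^*$, we may assume that all weights are $1$. The $p$-bases then reduce to a $p$-basis of $\kappa$. Similarly a sequence $e$ of elements of the algebras $\Ac$, of limit norm $\psi$, has a \emph{leading form} $G$ over $\kappa$. It will always be a polynomial, and $\varphi e$ reduces to $\widehat G$. A monomial is \emph{trivial} if it lies in $\Tc_2$ (in $\Tc_1$ when $\ell=0$).

In our charts we will have $r<1$, and the residue $\bar x$ of $X(P)$ will lie outside $\kappa$. We will construct elements
\[
e=c+\ell(\upsilon)+z^p=\sum_{l\leq D}e_lX^l
\]
which are \emph{reduced}. This means that each term $e_lX^l$ is zero in the limit or has a nontrivial leading form; for $l=0$ we ask this only if $|e_0|>1$.

If $\psi<r^{-D}$, then Proposition~\ref{prop:change} applies to some chart of the sequence, and we are done. \emph{So we suppose that $\psi\geq r^{-D}>1$, and seek a contradiction.}

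In each chart we can find $y,z\in\Ac$ such that $e+\ell(y)+z^p$ has absolute value at most $1+\varepsilon$ at $P$, where $\varepsilon$ tends to $0$. Apply Lemma~\ref{lemm:prep} to the expansions, with $\rho_i=r_i$. The lower terms of $\ell(y')$ have norm $\leq\psi^{1/p}$. In the limit we obtain:
\begin{equation}\label{eq:coeff}
\begin{minipage}{0.85\textwidth}
the term in $\tau^\beta$ of $\varphi e$ is trivial, up to an error of norm $\leq\max(\mathbf r^{-\beta},\psi^{1/p})$.
\end{minipage}
\end{equation}
In particular,
\begin{equation}\label{eq:star}
\text{every monomial $\tau^\beta$ of $\widehat G$ with $\mathbf r^{-\beta}<\psi$ is trivial.}
\end{equation}

Discard the trivial monomials of $G$. Let $G_\mu(X)W^\mu$ be the remaining term of highest degree in $W$, and $l=\deg G_\mu$. Then $G_\mu\notin\Tc_i$, where $i=0$ if $p\nmid\mu$, $i=2$ if $q\mid\mu$ and $\ell\neq0$, and $i=1$ otherwise. With $o$ as in Lemma~\ref{lemm:order}, the series $\widehat G$ has a nontrivial monomial of degree $\mu$ in $\tau_W$ and degree $o$ in the other variables.

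Call the chart \emph{generic} if $r_W$ differs from the minimum of the other radii.

\begin{lemma}\label{lemm:crit}
Assume that $\psi\geq r^{-D}$ and that \eqref{eq:star} holds. Then $\mu>0$. If the chart is generic and $\mu<D$, then $\mu+o>D$. In that case, neither of the following can hold.
\begin{enumerate}[label=(\alph*)]
\item $q\mid D$ and $\mu+l/2<D$.
\item $D=p$, and $G_\mu$ involves only the monomials $1,X,X^p$.
\end{enumerate}
\end{lemma}
\begin{proof}
By \eqref{eq:star} we have $\mu+o\geq D$. So $\mu>0$, by Lemma~\ref{lemm:order}~(iv). If $\mu+o=D$ with $\mu,o>0$, genericity gives $\mathbf r^{-\beta}<r^{-D}$, contradicting \eqref{eq:star}. In case (a), Lemma~\ref{lemm:order} gives $\mu+o\leq D$. In case (b), the polynomial $G_\mu$ has no repeated factor vanishing at $\bar x$, so that $o\leq1$.
\end{proof}

\subsection{Case (I)}\label{sub:one}
Take $E=M$, $X=x-\xi$ and $\varrho=|x-\xi|$, where $\xi\in M$ and $\varrho$ tends to $\dist(x,M)$. Then $\bar x\notin\kappa$, and $r_X<1$ because $x$ is not centred. Working downwards in $l$, add terms $\ell(\upsilon X^{l/q})$ and $(zX^{l/p})^p$ which make $|e_l|$ minimal in the limit. Then $e$ is reduced. There is no variable $W$, so $\mu=0$. This contradicts Lemma~\ref{lemm:crit}.

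\subsection{Case (II)}\label{sub:two}
The field $M$ is the completion of a group algebra of $\Lambda$, so it has an orthogonal basis over $M^q$. Let $r$ be the radius of $x$. By Corollary~\ref{cor:top}, we may assume that $|c_D|r^D\geq1$ and that the leading monomial of $c_DX^D$ is nontrivial. We may also assume that all coefficients are Laurent polynomials.

Let $|\cdot|'$ range over a small neighbourhood of $|\cdot|$ among monomial norms, in which $a$ and $c_D$ keep their leading monomials. Let $T$ be large. Let $\xi$ be a Laurent polynomial with $|\xi|'\leq T$, and $\omega$ the leading monomial of $x-\xi$. We claim that $|\omega|'\leq T$. This is a contradiction: starting from $\xi=0$ we obtain infinitely many exponents with $|\omega|>r$ and all $|\omega|'\leq T$, whereas these conditions define a finite subset of $\Lambda$.

Take $\xi_1\in M$ with $|x-\xi_1|$ very close to $r$. Apply Lemma~\ref{lemm:prep} to $c(\xi_1+X)$, with one radius close to $r$ and the other large. At the intermediate radius $|\omega|$, the term of degree $D$ dominates the resulting polynomial. So, modulo elements $\ell(y)+z^p$, the polynomial $c(\xi+X)$ has leading form $c_D'(X-\omega)^D$ at radius $|\omega|$. Here $|c_D'|=|c_D|$, and $c_D'X^D$ is nontrivial. Let $i=0$ if $q\mid D$, and $i=D_p$ otherwise. The leading form contains a nontrivial multiple of $c_D\omega^{D-i}X^i$.

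At radius $T$ we have $|c(\xi+X)|'\leq|c_D|'T^D$. The proof of Lemma~\ref{lemm:prep} applies to these two monomial norms, since for $T$ large the lower terms of $\ell$ are negligible. It gives a representative satisfying both bounds. Its leading form differs from the previous one by trivial monomials, so it has a term with the exponent of $c_D\omega^{D-i}X^i$. Hence $|\omega|'\leq T$.

\subsection{Case (III): the chart}\label{sub:chart}
We may assume that the coefficients of $\ell$ and $c$ are polynomials in $y$. The \emph{$W$-degree} of a convergent series is the largest index of a term of maximal norm. The next lemma rests on MacLane's key polynomials \cite{Mac}.

\begin{lemma}\label{lemm:key}
For arbitrarily large $n$, we can write $M=\cl{E(w)}$, where $E$ contains $a$ and is isomorphic to an extension of $B$ of degree $n$, with the following properties. There is $\varrho_1>|w|$ such that $B[y]$ embeds, compatibly with evaluation at $w$, in the algebra $A_1$ of series in $W$ over $E$ converging for $|W|\leq\varrho_1$, and:
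\begin{enumerate}[label=(\roman*)]
\item a polynomial of degree $d$ has $W$-degree $\leq d/n$, and those of degree $<n$ are constant up to a uniform relative error $<1$;
\item for $w_0\in E$ with $|w_0|<\varrho_1$, the polynomials of degree $<in$ map onto $A_1/(W-w_0)^i$.
\end{enumerate}
\end{lemma}
\begin{proof}
The element $y$ is terminal. Let $\delta_n$ be its distance to the algebraic elements of degree $<n$. If some $\delta_n$ were the radius of $y$, the value group of $M$ would lie in $|B^\times|^{1/n!}$. So for arbitrarily large $n$ there is $\alpha$ of degree $n$ with $|y-\alpha|<\delta_n$. Let $\Phi$ be its minimal polynomial. Let $A_1$ be the completion of $B[y]$ for the supremum norm on a disc around $\alpha$, of radius strictly between $|y-\alpha|$ and $\delta_n$.

A polynomial $h$ of degree $<n$ has no root at distance $<\delta_n$. So $|h-h(\alpha)|\leq\theta|h|$ on the disc, for a fixed $\theta<1$. Lemma~\ref{lemm:lift} applies to $h(\alpha)\mapsto h$, with a $p$-basis containing $a(\alpha)$. Let $E$ be the image of $\iota$, and $W=\Phi$. Expansions in powers of $\Phi$ with coefficients of degree $<n$ are orthogonal. By successive approximation, $A_1$ is the algebra of series over $E$ converging for $|W|\leq|\Phi|$, and (i) holds.

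The same approximation shows that the polynomials of degree $<n$ map bijectively to $A_1/(W-w_0)$. So some polynomial of degree $n$ vanishes at $w_0$. By (i) it generates $(W-w_0)$, and (ii) follows.
\end{proof}

Applying the lemma once and replacing $B$ by $E$, we may assume that $a\in B$. We approximate the other coefficients again by polynomials, and apply the lemma with $n$ very large.

We translate $w$ by a sequence of elements of $E$, so that $|w|$ tends to $\dist(w,E)$. The radius of $w$ over $E$ is smaller than this distance, because the value group of $M$ is not finitely generated.

Consider the elements $Cx-C_1\in N^*$, where $C,C_1\in B^*[y]$ have degree $\leq\lceil n/2\rceil$. As $x\notin M$, they form a space of dimension $>n$ over $B^*$. The field $\kappa$ has degree $\leq n$ over the residue field of $B^*$. So one of these elements is a unit with residue outside $\kappa$. We take $\xi=C_1/C$, and the variable $X=x-\xi$ with radius $|x-\xi|$. Then $\bar x\notin\kappa$.

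For the radius $\varrho$ of $W$ we use one of two choices; in both $r_W<1$.
\begin{itemize}
\item The \emph{minimal} chart has $\varrho=|w|$. The residue $\bar w$ then lies outside $\kappa$.
\item A generic chart has $|w|<\varrho<\varrho_1$. One exists, because $r_W$ is proportional to $1/\varrho$, while the other radii do not depend on $\varrho$.
\end{itemize}

\subsection{Case (III): the centres}\label{sub:centres}
We consider effective divisors $\Delta$ on $\mathbb P^1_B$, supported at points of degree $<n$. The \emph{height} of $\Delta$ is $\deg(\Delta)/n$. A function with poles bounded by $\Delta$ has $W$-degree at most this height. This holds at radius $\varrho_1$, so it also bounds the degree of limit leading forms at radius $\varrho$. When $\deg\Delta\geq in-1$, such functions realise every class modulo $W^i$.

The poles of $\xi$ are bounded by a divisor $\Gamma$ of degree $\lceil n/2\rceil$. So the coefficient of $X^l$ in $c(\xi+X)$ has poles $\leq(D-l)\Gamma+O(1)\infty$. We neglect errors $O(1/n)$ in heights. We write $[h]$ for the least multiple of $p$ strictly larger than $h$.

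We reduce the coefficients downwards in $l$, adding $\ell(\upsilon_iX^i)$ when $l=iq$, and $(zX^{l/p})^p$ when $p\mid l$. At each step take series $\upsilon^\circ,z^\circ$ making the norm of the coefficient nearly minimal. Choose a rational function $\upsilon_i\equiv\upsilon^\circ$ modulo $W^{j_i}$. Suppose that the coefficient then has poles $\leq p\Delta$, of height $h<j_iq$. Enlarge $\Delta$ at infinity to degree $n[h]/p-1$, and choose $z\equiv z^\circ$ modulo $W^{[h]/p}$ with these poles. The resulting $e_l$ has $W$-degree $<[h]$. It differs from the nearly minimal coefficient by $a(\upsilon_i-\upsilon^\circ)^q+(z-z^\circ)^p$, a multiple of $W^{[h]}$. So its norm is no larger. For $l=0$ the lower terms of $\ell$ also contribute, but they are smaller than this difference, or of norm $\leq1$.

Thus $e$ is reduced. Let $\mu_l$ be the $W$-degree of $e_l$. We use two choices of centres.

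\smallskip
\emph{Standard centres.} Let $d=\lfloor D/q\rfloor$. For $0\leq i\leq d$, let $m_i$ be the least positive odd integer $\geq D/q-i$, and $j_i=(m_i+1)/2$. We allow $\upsilon_i$ the poles $m_i\Gamma$, completed at infinity to degree exactly $j_in-1$. The part at infinity has height $1/2$. The lower terms of $\ell(\upsilon_{i'}X^{i'})$, for $i'>i$, add no poles to the coefficient of $X^{iq}$ beyond those of $a\upsilon_i^q$. Hence
\begin{equation}\label{eq:std1}
\mu_{iq}<j_iq.
\end{equation}
Since $m_i+i\leq2D/q$, for $q\nmid l$ these lower terms only add a pole at infinity, of height $\leq l_p/2$. Put $h_l=(D-l+l_p)/2$, and let $D^+$ be the least multiple of $p$ which is $\geq D$. For $q\nmid l$ we get
\begin{equation}\label{eq:std2}
\mu_l\leq h_l\ \text{ if }p\nmid l,\qquad\mu_l<[h_l+(D^+-D)/2]\ \text{ if }p\mid l.
\end{equation}

\emph{Dirichlet centres.} These are used when $p\mid D$ and $q\leq D<3q/2$. We take $j_0=j_1=1$. A class modulo $W$ imposes $n$ linear conditions on a numerator and a denominator. So we may choose $\upsilon_1$ with poles $\Gamma'$ of height $1/2$, and $\upsilon_0$ with poles $\Gamma+\Gamma''$, where $\Gamma''$ has height $1/4$. Then $\mu_l<[h_l]$, and $\mu_l\leq h_l$ if $p\nmid l$, where now
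\[
h_0=\frac D2+\frac q4,\qquad h_l=\frac D2\ \text{ if $l\mid q$},\qquad h_l=\frac{D-l}2\ \text{ otherwise}.
\]
All these numbers are $<q$, so that $\mu_l<q$.

Suppose that $q\geq p^2$, and let $h_l'$ be the height computed without the terms $a\upsilon_i^q$. Then
\begin{equation}\label{eq:first}
h'_l+l/2\leq D/2+q/(2p).
\end{equation}
We can reduce $e_l$ in the same way modulo sums $\sum a^\beta z_\beta^p$. This shows that a monomial $W^\mu X^l$ of $G$ lying outside $\kappa^p[a][W^p,X^p]$ satisfies $\mu<[h_l']$.

\subsection{Case (III): the contradiction}\label{sub:cases}
There are three cases.

\smallskip
\textbf{(A)} \emph{$p\mid D$ and $q\leq D<3q/2$.} We use Dirichlet centres and a generic chart. Here we only need $\deg c\leq D$. We have $0<\mu<q$, and by Lemma~\ref{lemm:crit} it suffices to prove that $\mu+o\leq D$.

Let $D=p$. If $G_\mu$ has a term of degree strictly between $1$ and $p$, then $\mu\leq(p-2)/2$ and $o\leq p/2$. Otherwise we are in case (b) of Lemma~\ref{lemm:crit}.

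Let $D>p$, so that $q\geq p^2$. If $G_\mu W^\mu$ lies in $\kappa^p[a][W^p,X^p]$, then $\mu\leq h_l$ and $o\leq l/2$, so that $\mu+o\leq(D+q)/2\leq D$. Otherwise Lemma~\ref{lemm:order}~(i), (ii) and \eqref{eq:first} give
\[
\mu+o\leq D/2+q/(2p)+p-1\leq D.
\]

\textbf{(B)} \emph{$q\mid D$ and $D\geq2q$.} We use standard centres and a generic chart. For $l=iq$, \eqref{eq:std1} gives $\mu+l/2<D/2+q\leq D$. For $p\nmid l$, we have $\mu+l/2\leq(D+1)/2<D$. For any other $l$ we have $q\geq p^2$, and $\mu+l/2<D/2+q/(2p)+p\leq D$. This is case (a) of Lemma~\ref{lemm:crit}.

\smallskip
\textbf{(C)} \emph{$q\nmid D$, and either $p\nmid D$ or $D\geq3q/2$.} We use standard centres and the minimal chart. We first bound the radius $r_X$ from below.

Let $Q<q$ be a power of $p$, with $Q=1$ if $p\nmid D$. Let $\psi_Q$ be the norm of $\partial_X^{(Q)}e$. This derivative involves only coefficients $e_l$ with $l_p\leq Q$, and for $Q>1$ its leading form is not a $p$-th power. Apply Lemma~\ref{lemm:order} to the highest nontrivial term in $W$ of this form, and use \eqref{eq:std2}. The expansion of the form has a monomial of degree $\leq\nu_Q$ which is nonzero if $Q=1$, and not a $p$-th power if $Q>1$, where
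\[
\nu_1=D/2,\qquad\nu_Q=D/2+p-1\quad(Q>1).
\]
When $(q,D)=(4,6)$ we can take $\nu_2=3$: indeed only $e_2,e_3,e_6$ are involved, and $\mu_2\leq3$, $\mu_3\leq2$, $\mu_6\leq1$.

Put $\theta_Q=(Q+\nu_Q)/D$. Then $1/2\leq\theta_Q<1$; for $Q>1$ this follows from $q\geq p^2$ and $D\geq 3q/2$. The monomial just found comes from a term of $\varphi e$ whose exponent is not divisible by $q$. So \eqref{eq:coeff} gives
\begin{equation}\label{eq:psiQ}
\psi_Q\leq\psi^{\theta_Q}.
\end{equation}
The centres $\upsilon_i$ do not affect $e_D$. By Corollary~\ref{cor:top} we may thus assume that $\psi_{D_p}\geq r_X^{-D}$. With $\theta=\theta_{D_p}$ we obtain
\[
r_X^{-1}\leq\psi^{\theta/D}.
\]

Now exchange the roles of the variables. Let $H(W)X^l$ be the nontrivial term of $G$ of highest degree in $X$, and $o'$ the order of $H$ at $\bar w$ given by Lemma~\ref{lemm:order}. By \eqref{eq:star}, it suffices to prove that
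\[
\theta l+o'<D.
\]

Let $l=iq$. Then $o'\leq j_iq/2$, by \eqref{eq:std1} and Lemma~\ref{lemm:order}~(iii). We have $j_d=1$, $j_i\leq(d-i+3)/2$ and $\theta\geq1/2$. So $\theta l+o'\leq\theta dq+q/2$. This is less than $D$ in each case:
\begin{itemize}
\item if $p\nmid D$, it is less than $(d+1)q/2+1\leq D$;
\item if $p\mid D$ and $d=1$, it is less than $3q/2\leq D$;
\item if $p\mid D$ and $d\geq2$, it is less than $(d+1)q/2+D_p+p-1\leq dq+D_p\leq D$.
\end{itemize}

Let $q\nmid l$. When $p\mid D$, this is excluded by \eqref{eq:psiQ} with $Q=l_p$. When $p\nmid D$, the case $Q=1$ shows that $p\mid l$. Hence $q\geq p^2$, and $l\leq D^+-p$. Using $\theta=1/2+1/D$, \eqref{eq:std2} and Lemma~\ref{lemm:order}~(iii), we find
\[
\theta l+o'<\frac l2+1+\frac{D^+-l+q/p}4+\frac p2\leq\frac D2+\frac{3p+2+q/p}4\leq D,
\]
since $D\geq q+1$. This completes the proof of Proposition~\ref{prop:additive}.\qed

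\section{Purely inseparable extensions}\label{sect:insep}
\begin{lemma}\label{lemm:extend}
Let $K=\cl{N(u)}$, where $u$ is centred of radius $1$ and is a solution of $(\ell,c)$, with $\ell\neq0$. Consider a chart on $N$ in which $c=e(P)$, with $|e|\leq T^q$ and $T\geq1$. Extend $\varphi$ to $\Ac[u]$ by fixing $u$. If $\rho_i\leq\min(r_i,1/T)$ for all $i$, then $|\varphi h|_\rho=|h(P)|$ for every $h\in\Ac[u]$.
\end{lemma}
\begin{proof}
Let $t>1$. Choose $y,z\in\Ac$ such that $e+\ell(y)+z^p$ has absolute value $<t$ at $P$. Then $|u-y(P)|^q\leq t$. By Lemma~\ref{lemm:prep}, the non-constant part of $\varphi y$ has $\rho$-norm $\leq t^{1/q}$. So $|\varphi(u-y)|_\rho\leq t^{1/q}$. Expand $h$ in powers of $u-y$, and let $t$ tend to $1$.
\end{proof}

\begin{proposition}\label{prop:insep}
Let $1\leq m\leq3$, and assume that every field in $\Cc_j$ is $j$-simple for $1\leq j<m$. Let $K$ be $m$-simple. If $m=3$, assume that its value group is not finitely generated. Then $L=K(f^{1/p})$ is $m$-simple for every $f\in K$.
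\end{proposition}
\begin{proof}
Assume the contrary. We are free to make admissible extensions, to multiply $f$ by a nonzero $p$-th power, and to add a $p$-th power to it. By Lemma~\ref{lemm:basis}, we may also change $f$ by less than $\|f\|$. None of the resulting fields $K$ lies in $\Cc_{m-1}$, so all the generators below are terminal.

Among all these choices, take $K=\cl{N(u)}$ with $N\in\Cc_{m-1}$, and $f\in N[u]$ of minimal degree $s$. If $s=0$, then $L$ is generated by $u$ over $N(f^{1/p})$. If $s=1$, it is generated by $f^{1/p}$ over $N$. So $s\geq2$.

\smallskip
\emph{Step 1: the generator is centred.} Adding a Gauss variable and rescaling, we may assume that $\|f\|=1$. Then $(0,f)$ is an equation over $K$. By Corollary~\ref{cor:top} the radius of $u$ is positive, and we may assume that it is $1$.

Let $g\in K$ with $\|g\|\leq1$. By \eqref{eq:cauchy} we have $|\partial^{(i)}g|\leq1$ for $p\nmid i$, and $\|\partial^{(i)}g\|\leq1$ for $p\mid i$. Call $i\geq1$ \emph{critical} for $g$ if equality holds. Applying \eqref{eq:cauchy} to $\partial g$, we see that no $i\geq2$ prime to $p$ is critical.

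So $p\mid s$, by Corollary~\ref{cor:top}. By Proposition~\ref{prop:additive}~(I), the element $u$ is centred. By (II) we have $m\geq2$. By Corollary~\ref{cor:top} again, $s$ is critical for $f$.

\smallskip
\emph{Step 2: an additive equation for $u$.} Choose a polynomial $g$ with $\|g\|\leq1$ whose largest critical index $q$ is $\geq2$ and minimal. Every critical index $i$ of $g$ is a power of $p$; otherwise $\partial^{(i-i_p)}g$ would contradict minimality. In particular the derivatives $\partial^{(p^i)}g$ have no critical index.

Expand $g$ around $u_0\in N$, with $|u-u_0|$ close to $1$. The non-critical terms are $p$-th powers up to an error $<1$. The linear coefficient has absolute value $\leq1$, and each other critical coefficient $b$ has $\|b\|=1$. The disc of radius $1$ around $b^{1/p}$ defines an admissible extension, in which $|b-\eta^p|=1$. After these extensions, $u$ is a solution of an equation $(\ell,c)$ over $N$, with $\ell$ of degree $q$. Treating the leading coefficient of $f$ in the same way, we may assume that
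\begin{equation}\label{eq:lead}
|\partial_u^{(s)}f-h^p|\leq1\quad\text{for some }h\in K.
\end{equation}
This property survives all the changes made below.

By hypothesis, we may assume that $N=\cl{M(x)}$ with $M\in\Cc_{m-2}$. Approximate $c$ and the coefficients of $\ell$ by polynomials in $x$. Let $\eta$ be a Gauss variable of radius slightly larger than that of $x$, and replace $M$ by $\cl{M(x+\eta)}\in\Cc_{m-2}$. The coefficients of $\ell$ are at distance $<1$ from their values at $x+\eta$. So an equivalent equation has a presentation over $M$.

For any presentation over $M\in\Cc_{m-2}$, one of the conditions of Proposition~\ref{prop:additive} holds after an admissible extension. Indeed, if $x$ is centred and $m=3$, then $M$ is $1$-simple and has the same value group as $K$. Applying that proposition repeatedly, and translating $u$, we reach $\deg c<q$.

\smallskip
\emph{Step 3: normalising $f$.} Let $r_x$ be the radius of $x$ over $M$. As $\deg c<q$, Lemma~\ref{lemm:extend} applies to the direction $x$ in a chart of large radius. So $x$ also has radius $r_x$ over $\cl{M(u)}$, and \eqref{eq:cauchy} holds in both variables. Critical pairs $(i,j)$ are defined as in Step 1, using $\partial_u^{(i)}\partial_x^{(j)}f$ and the factor $r_x^j$. If $(i,j)$ is critical and $i+j\geq2$, then $p$ divides $i$ and $j$.

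Approximate $f$ by an element of $M[u,x]$ of degree $s$ in $u$. Choose $u_0\in M[x]$ with $|u-u_0|$ close to $1$, and then a Gauss variable $\eta$ of radius slightly larger than $r_x$. Replace $M$ by $\cl{M(x+\eta)}$, and expand $f$ around $(u_0(x+\eta),x+\eta)$. The non-critical terms may be dropped.

Thus $f$ is the sum of a linear form and a polynomial in $u^p,x^p$, and its total degree $D\geq s$ has not increased. Its terms of degree $D$ are critical. If $D=s$, we may assume by \eqref{eq:lead} that the coefficient of $u^s$ lies in $M^\circ$.

Choose all the data, with $\deg c<q$, so that $D$ is minimal. It is impossible to arrange that
\begin{equation}\label{eq:goal}
\text{every monomial of $f$ involving $x$ has total degree $<D$.}
\end{equation}
For $D>s$ this would lower $D$. For $D=s$ the polynomial $f$ would have degree $<s$ in $x$ over $\cl{M(u)}\in\Cc_{m-1}$. We now obtain a contradiction in each of the cases (I), (II), (III).

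\smallskip
\emph{Step 4: case \textup{(II)}.} There is a critical monomial $bu^ix^j$, with $i+j=D$ and $j\geq1$. We may assume that $|b|=\|b\|$, and that all coefficients are Laurent polynomials. Put $g=c(x)+\ell(u)$ and $F=\partial_u^{(i)}f$. We use the nearby monomial norms $|\cdot|'$ of \ref{sub:two}. Let $T$ be large, and $T_1=T^{1-1/(2q)}$. Let $\upsilon,\xi$ be Laurent polynomials with $|\upsilon|'\leq T_1$ and $|\xi|'\leq T$.

Suppose that $|u-\upsilon|\geq|x-\xi|/r_x$, and let $\omega$ be the leading monomial of $u-\upsilon$. By Taylor's formula at $(u,x)$, the element $g(\upsilon,\xi)$ is $-a\omega^q$ modulo $p$-th powers and smaller terms. So it has a term with the exponent of the leading monomial of $a\omega^q$. As $|g(\upsilon,\xi)|'\leq|a|'T_1^q$, we get $|\omega|'\leq T_1$.

Otherwise let $\omega$ be the leading monomial of $x-\xi$. Then $F(\upsilon,\xi)$ is $\pm b\omega^j$ modulo $p$-th powers and smaller terms. As $|F(\upsilon,\xi)|'\leq|b|'T^j$, we get $|\omega|'\leq T$.

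So we can improve $(\upsilon,\xi)$ indefinitely, using exponents in a finite set. This is absurd.

\smallskip
\emph{Step 5: cases \textup{(I)} and \textup{(III)}.} Use the limit chart of \ref{sub:one}, resp.\ a generic chart with Dirichlet centres. As $\deg c<q$, there is a single centre $\upsilon=\upsilon_0$. By \ref{sub:one}, resp.\ by case (A) of \ref{sub:cases}, with $q$ in place of $D$, the reduced element $e$ satisfies
\[
T_0:=\max(1,|e|^{1/q})<1/r.
\]
Put $U=u-\upsilon(P)$, so that $|U|\leq T_0$.

Write $f=\sum_{i\leq s}f_iU^i$, where $f_i$ has degree $\leq D-i$ in $X$. For $p\mid i$ and $i<D$, reduce $f_i$ modulo $p$-th powers. In case (III) we do this as in \ref{sub:centres}. The coefficient of $X^l$ has poles $\leq(D-i-l)(\Gamma+\Gamma'')+O(1)\infty$, of height $\frac34(D-i-l)$. So after reduction its $W$-degree is $<\max(D-i-l,p)$. The remaining nonzero $f_i$ have norm $\leq1$.

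Let $T\geq T_0$ be minimal such that $|f_i|\leq T^{D-i}$ for all $i$. We claim that $T<1/r$. If not, then $|f_i|=T^{D-i}\geq r^{-(D-i)}$ for some multiple $i<D$ of $p$. The element $F=\partial_u^{(i)}f$ differs from $f_i$ by multiples of the $f_{i'}U^{i'-i}$ with $i'>i$. Their expansions have norm $\leq T^{D-i'}T_0^{i'-i}<|f_i|$. Now $\|F\|\leq1$. So by Lemma~\ref{lemm:extend}, the leading form of $f_i$ satisfies \eqref{eq:star} over the residue field of $K^*$. Here the trivial monomials are the $p$-th powers, and the radii are $\min(r_i,1/T_0)$. These radii have the same minimum, and are still generic.

We apply Lemma~\ref{lemm:crit} with $D-i$ and $p$ in place of $D$ and $q$. In case (I) we have $\mu=0$. In case (III), the bound on $W$-degrees puts us in case (a) if $D-i\geq2p$, and in case (b) if $D-i=p$. This proves the claim.

So some chart of the sequence has a direction of radius $r$, and a number $1\leq T<1/r$, with $|e|\leq T^q$ and $|f_i|\leq T^{D-i}$. Carry out the construction of Proposition~\ref{prop:change}, taking $t^s\rho T<1$. The equation gets a presentation $N'=\cl{M'(\eta)}$ of degree $<q$, with $M'\in\Cc_{m-2}$. Its solution is $u'=U-y'(-\eta)$, where $|y'|_1\leq T$ and $|u'|\leq t$.

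Expand $f$ in $u'$ and $\eta$ over $M'$. The term in $u'^i\eta^j$ has absolute value $\leq t^sT^{D-i}\rho^j$. This is $\leq t^s\rho T<1$ when $j\geq1$ and $i+j\geq D$. Dropping these terms, we obtain \eqref{eq:goal}.
\end{proof}

\begin{theorem}\label{th:analytic}
Let $L\in\Cc_2$, or let $L\in\Cc_3$ have a value group which is not finitely generated. Then $L^\circ$ is ind-smooth.
\end{theorem}
\begin{proof}
We proceed by induction on $m$, with $L\in\Cc_m$. A finite purely inseparable extension is a tower of extensions of degree $p$. So $L$ is $m$-simple by Propositions~\ref{prop:temkin} and~\ref{prop:insep}, and Proposition~\ref{prop:simple} applies.
\end{proof}

\begin{theorem}\label{th:main}
Let $V$ be a valuation ring containing a field $k'\supset k$, whose fraction field has transcendence degree $\leq4$ over $k'$. Then $V$ is ind-smooth over $k$.
\end{theorem}
\begin{proof}
The rank of $V$ is finite, and the hypothesis passes to $V_\pp$ and $V/\pp$. By Corollary~\ref{cor:comp}~(i), we may assume that the rank is one. Passing to a filtered union, we may assume that $k'$ and the fraction field are finitely generated over $k$. We may also assume that $V$ is not discrete.

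The completed fraction field $L$ then lies in $\Cc_3$. If $L\notin\Cc_2$, its value group has rational rank one. Being dense, this group is not finitely generated. We conclude by Theorem~\ref{th:analytic} and Corollary~\ref{cor:comp}~(ii).
\end{proof}

\section{Detection by smooth schemes}\label{sect:detect}
\begin{corollary}\label{cor:detect}
Let $X$ be an integral $k$-variety, and $V$ a valuation ring of $k(X)$ whose centre on $X$ has codimension $\leq4$.
\begin{enumerate}[label=(\roman*)]
\item The morphism $\Spec V\to X$ factors through a smooth $k$-variety.
\item Let $H$ be a functor from local $k$-algebras to abelian groups which commutes with filtered colimits. If $H$ vanishes on the local rings of smooth varieties, then $H(V)=0$.
\end{enumerate}
\end{corollary}
\begin{proof}
Lift to $V$ a transcendence basis of the residue field of the centre. It generates a field $k'$ to which Theorem~\ref{th:main} applies. This gives (i). For (ii), localise the smooth algebras at the centres of $V$.
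\end{proof}

Over an imperfect field, a purely inseparable alteration can destroy rational points. This is the difficulty behind hypothesis (R4) of \cite{ADF}; see also \cite{KK2}. Theorem~\ref{th:main} leaves the residue field unchanged, and gives the following.

\begin{corollary}
Let $k'$ be a field finitely generated over $k$, and $X$ an integral $k'$-variety of dimension $\leq4$. Let $x\in X$ be the centre of a valuation of $k'(X)/k'$ with residue field $k'$. There is a dominant morphism $Y\to X$, with $Y$ integral and smooth over $k'$, and a rational point of $Y$ above $x$. In particular, the $k'[[t]]$-points of $X$ specialising to $x$ are Zariski dense.
\end{corollary}
\begin{proof}
By Theorem~\ref{th:main}, the inclusion of $\mathcal O_{X,x}$ in the valuation ring factors through local morphisms via a regular local ring $S$, essentially of finite type over $k$. The ring $S$ contains $k'$ and has residue field $k'$. It is therefore the local ring of a smooth $k'$-variety at a rational point. Formal arcs through such a point are dense.
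\end{proof}

\end{document}
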